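\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{f_{\rm init}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\medskip\noindent{\em #1}\par\nopagebreak\smallskip\noindent}

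\begin{document}
\title[Failure of Landau damping for the HMF model]{Failure of nonlinear Landau damping rates for inhomogeneous states of the HMF model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that nonlinear Landau damping in Sobolev spaces, which holds near the stable homogeneous states of the Hamiltonian Mean Field (HMF) model, does not extend to its inhomogeneous states. For a generic nonnegative datum in the Schwartz class or in a weighted Sobolev space, the magnetization does not converge to any nonzero limit at the rate $1/t$ or faster. No smallness is assumed. Near the smooth states that are orbitally stable by the criterion of Lemou, Luz and M\'ehats, no algebraic rate holds uniformly: for any $\alpha>1$, a perturbation of size $\eps$ can remain hidden until time $\eps^{-\alpha}$ and then produce a field of size almost $\eps$. The proof constructs exact solutions in which faint fast beams carry a prescribed cascade of echoes.
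\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{The HMF model}
This paper concerns the large time behavior of the Hamiltonian Mean Field (HMF) model \cite{AR}, the Vlasov equation for particles on a circle with an attractive cosine interaction. It is the simplest setting in which to ask whether a self-bound system relaxes without collisions. Near stable homogeneous states, Faou and Rousset \cite{FR} proved nonlinear Landau damping in weighted Sobolev spaces, at rates that improve with the regularity. For the Vlasov--Poisson system the corresponding theorem holds in analytic and Gevrey classes \cite{MV,BMM}, but does not in general extend to Sobolev spaces \cite{LZ,Bed}; see also \cite{Luo}.

For inhomogeneous states, Lemou, Luz and M\'ehats \cite{LLM} proved orbital stability under the linear criterion of \cite{Og}. Linear damping, at the rate $t^{-2}$ in general and $t^{-3}$ for even perturbations, was predicted in \cite{BOY} and studied rigorously by Faou, Horsin and Rousset \cite{FHR}, who left its nonlinear counterpart open. The linear theory modulo symmetries is developed in \cite{BGHP}. The closest nonlinear result is due to Faou, Rousset and Seetohul \cite{FRS}. For a class of states, and even Sobolev perturbations of size $\eps$, both supported inside the separatrix, they prove algebraic decay up to times of order $1/\eps$. We prove here that there is no global analogue of \cite{FR} near any smooth inhomogeneous state.

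Let $\TT=\RR/2\pi\ZZ$. With the magnetization written as a complex number, the model reads
\begin{equation}\label{hmf}
\pa_tf+v\pa_\theta f+\Im\big(M_fe^{-i\theta}\big)\pa_vf=0,\qquad M_f=\iint_{\TT\times\RR}e^{i\theta}f\,d\theta dv,
\end{equation}
with $f(0)=\fin\ge0$. We write $M(t)=M_{f(t)}$. The characteristics solve $\ddot\theta=\Im(Me^{-i\theta})$. By Gronwall's lemma, \eqref{hmf} is globally well posed in $L^1$, and $M$ depends continuously on $\fin\in L^1$, locally uniformly in time. The flow preserves the mass and the energy
$$\mathcal H(f)=\frac12\iint v^2f\,d\theta dv-\frac12|M_f|^2.$$
It also preserves the class of \emph{even} functions, $f(-\theta,-v)=f(\theta,v)$, for which $M$ is real. A steady state translated at speed $c$ has magnetization $M_\infty e^{ict}$, and it is inhomogeneous when $M_\infty\neq0$.

\subsection{Statement of the main results}
Let $\cS$ be the Schwartz space on $\TT\times\RR$, with the norms
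$$\|f\|_N=\max_{|\beta|\le N}\ \sup\,\langle v\rangle^N|\pa^\beta f|,\qquad \langle v\rangle=(1+v^2)^{1/2}.$$
Let $X$ be either $\cS$ or a space $H^s_\nu=\{f:\langle v\rangle^\nu f\in H^s\}$ with $s\ge0$, $\nu>5/2$. We denote by $X_+$ either the set of its nonnegative elements or the set of its nonnegative even elements. Both are complete metric spaces, and the following theorem holds for both.

\begin{theorem}[Generic solutions]\label{thm1}
There is a dense $G_\delta$ subset $\mathcal G$ of $X_+$ such that, for all $\fin\in\mathcal G$, $M_\infty\in\CC\setminus\{0\}$, $c\in\RR$ and $\gamma>0$,
\begin{equation}\label{nodamp}
\limsup_{t\to+\infty}\ t\,\big|M(t)-M_\infty e^{ict}\big|=+\infty,\qquad
\int_0^{+\infty}t^\gamma\,\big|M(t)-M_\infty e^{ict}\big|\,dt=+\infty.
\end{equation}
If $X=H^s_\nu$, the factor $t$ in the first assertion can be replaced by $t^{1-\kappa}$, for some $\kappa=\kappa(s,\nu)>0$.
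\end{theorem}

Our second result concerns the smooth states covered by \cite{LLM}.

\begin{assumption}\label{ass}
The steady state $f_0=F(e_0)$, where $e_0=\frac{v^2}2-m_0\cos\theta$ and $m_0=M_{f_0}>0$, belongs to $\cS$. The function $F$ is continuous. For some $e_*\le+\infty$, it is $C^1$ with $F'<0$ on $(-\infty,e_*)$, and it vanishes beyond $e_*$. Finally,
$$\kappa_0=\iint|F'(e_0)|\,\big(\cos\theta-\overline{\cos\theta}\,\big)^2d\theta dv<1,$$
where the bar denotes the time average along the orbits of $e_0$.
\end{assumption}

The magnetized Maxwell--Boltzmann states are examples \cite{FHR}. Under Assumption \ref{ass} we shall use two results of \cite{LLM}.
\begin{itemize}
\item[(S1)] There is $C>0$ such that $\|f-f_0\|_{L^1}^2\le C(\mathcal H(f)-\mathcal H(f_0))$ for every finite energy $f$ which is equimeasurable with $f_0$ and has $M_f$ real and close enough to $m_0$.
\item[(S2)] One has $\sup_{t\ge0}\big||M(t)|-m_0\big|\to0$ as $\|\langle v\rangle^2(\fin-f_0)\|_{L^1}\to0$.
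\end{itemize}

\begin{theorem}[Late revival of the field]\label{thm2}
Let $f_0$ satisfy Assumption \ref{ass}, and let $N\ge4$, $\alpha>1$, $\gamma>0$. For every small enough $\eps>0$, there is an even nonnegative $\fin\in\cS$ with $\|\fin-f_0\|_N\le\eps$ such that, with $t_\eps=\eps^{-\alpha}$,
$$\sup_{0\le t\le t_\eps}|M(t)-m_0|\le\eps^{\alpha},\qquad
\sup_{t_\eps\le t\le t_\eps+1}|M(t)-M(t_\eps)|\ge\eps^{1+\gamma}.$$
\end{theorem}

Since $\alpha$ is arbitrary, no estimate $|M(t)-M_\infty|\le C\langle t\rangle^{-\gamma}$ with $\gamma>0$ holds uniformly on a neighborhood of $f_0$ in $\cS_+$, even if $M_\infty$ depends on the datum.

\begin{remark}
The restriction $M_\infty\ne0$ in Theorem \ref{thm1} is necessary, by \cite{FR}. It can be dropped wherever $|M|$ stays away from zero. This is the case near $f_0$ by (S2), and on the whole open set $\{\mathcal H<0\}$. There, generic solutions relax to no steady or travelling state at the rate $1/t$.
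\end{remark}

\begin{remark}
Our results are about rates: we do not decide whether $M(t)$ converges. The perturbations contain fast particles and are small in polynomially weighted norms. We make no claim about Gevrey or analytic perturbations, nor about perturbations with Gaussian weights or with a fixed compact support, such as those of \cite{FRS}.
\end{remark}

The mechanism is as follows. When $M\ne0$, the motion of a particle of large velocity $w$ has a second harmonic of relative size $|M|/w^2$. Consider a beam of such particles, with a spatial modulation of amplitude $a$. If it receives a pulse of frequency $2w$ at time $t/2$, it emits an echo of frequency $w$ at time $t$, amplified by a factor of order $at|M|/w^2$. We invert this relation repeatedly. A prescribed final burst is traced back through ever smaller pulses, until what remains can be supplied by a tiny change of the initial datum. The bulk of the distribution, whose motion may be chaotic, enters only through finitely many moments, which are found by a fixed point argument.

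Echoes go back to \cite{GOM}, and their cascades to \cite{MV}. The amplification of a high frequency seed by a smooth modulation is the idea of \cite{Bed}, and expansions in elementary waves like those of Section \ref{sec3} appear in \cite{GNR}. Fixed points on the field were used for Landau damping in \cite{CM}, and the use of Baire's theorem to pass from long times to infinite time is in the spirit of \cite{Hani}.

In Section \ref{sec2} we straighten the motion of fast particles. In Section \ref{sec3} we build an approximate cascade, which is corrected to an exact solution in Section \ref{sec4}. Section \ref{sec5} contains the proofs of Theorem \ref{thm2} and of Proposition \ref{noball} below.

\subsection{Proof of the generic absence of damping}
For $n\ge1$, $\gamma\in(0,1]$ and a positive function $\varpi$, let $\cD(n,\gamma,\varpi)$ be the set of data for which there exist $M_\infty$ and $c$, with $1/n\le|M_\infty|\le n$ and $|c|\le n$, such that for all $t\geq 0$
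$$|M(t)-M_\infty e^{ict}|\le n\langle t\rangle^{-\gamma},\qquad\int_0^t|M(t')-M_\infty e^{ict'}|\,dt'\le n\varpi(t).$$
The pair $(M_\infty,c)$ is unique and lies in a compact set. By continuous dependence, $\cD(n,\gamma,\varpi)$ is therefore closed in $L^1$, and $(M_\infty,c)$ is a continuous function on it.

\begin{proposition}\label{noball}
For all $N\ge4$ and $\gamma\in(0,1]$, there is $\kappa\in(0,1/2)$ such that none of the sets $\cD(n,\gamma,\langle t\rangle^\kappa)$ contains a ball of $(\cS_+,\|\cdot\|_N)$.
\end{proposition}

Let us deduce Theorem \ref{thm1}. Every nonempty open subset of $X_+$ contains such a ball for some $N$. Hence the closed sets $X_+\cap\cD(n,1/n,\log(2+t))$ have empty interior. Let $\mathcal G$ be the complement of their union, and set $d(t)=|M(t)-M_\infty e^{ict}|$. If $d=O(1/t)$, then $\fin\notin\mathcal G$. Suppose that $\int t^\gamma d\,dt<+\infty$. The function $d$ is bounded, and it is Lipschitz because the kinetic energy is bounded. Thus $d(t)^2\le C\int_t^{t+1}d\le C t^{-\gamma}$, and again $\fin\notin\mathcal G$. This proves \eqref{nodamp}.

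If $X=H^s_\nu$, a single $N$ serves for all open sets. We then also remove the sets $\cD(n,1/2,\langle t\rangle^\kappa)$, whose union contains every datum with $d=O(t^{\kappa-1})$. \qed

\section{Fast particles in a slow field}\label{sec2}

The purpose of this section is to find coordinates in which fast particles move freely, although the field depends on time.

\subsection{Scales and slow functions}
Fix integers $N\ge4$ and $p\geq 8$, a bounded subset $\mathcal F$ of $\cS_+$, and a compact convex set $\cK\subset(\CC\setminus\{0\})\times\RR$ of pairs $(M_\infty,c)$. Let $m_*=\min_\cK|M_\infty|$. Our large parameter is $\lambda$, and we set
$$\Lambda=\lambda^3,\qquad V=\lambda^{10},\qquad k=10p(7N+20),\qquad\delta=\lambda^{-2k}.$$
The amplitude $a$ of the beams and the time $T$ of the burst are any numbers such that
\begin{equation}\label{aT}
0<a\le V^{-4},\qquad aT\ge V^4,\qquad T\le V^p.
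\end{equation}
In particular $T\ge V^8$ and $\lambda^k\ge T^{7N+20}$. It is convenient to prescribe the initial datum at time $\lambda$, and to work on the interval $J=[\lambda,T+1]$.

Constants in $\lesssim$ and $O(\cdot)$ may depend on $N,p,\mathcal F,\cK$ and on orders of differentiation or decay. They do not depend on $\lambda,a,T$, nor on the unknowns of the fixed point of Section \ref{sec4}. All statements are meant for $\lambda$ large. A function is \emph{negligible} if it is $O(\lambda^{-r})$ on $J$ for every $r$. When we work with even data, we take $\cK\subset\RR\times\{0\}$ and all fields real; we call this the \emph{even case}.

We fix two smooth cutoffs with values in $[0,1]$. The function $H$ is nondecreasing, vanishes on $\RR_-$ and equals $1$ on $[1,+\infty)$. The function $\zeta$ is even, equals $1$ on $[-1,1]$ and is supported in $[-2,2]$.

Let $\Gamma_l=\lambda^l$ for $l\le k$ and $\Gamma_l=\lambda^k\Lambda^{l-k}$ for $l\ge k$. Then
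$$\Gamma_l\Gamma_{l'}\le\Gamma_{l+l'}\le\Lambda^{l'}\Gamma_l .$$
A function $u$ on $\RR$ is \emph{slow of size $b$} if $|u^{(l)}|\lesssim b\,\Gamma_l$ for all $l\ge0$. Sizes multiply under products, a derivative costs a factor $\Lambda$, and slow functions of size $1$ are stable under composition with fixed smooth functions.

Given $(M_\infty,c)\in\cK$, set $L_\infty(t)=M_\infty e^{ic(t-\lambda)}$. A \emph{background} is a slow function $L$ of size $1$, equal to $L_\infty$ outside $[0,2T]$, such that
\begin{equation}\label{back}
\|L-L_\infty\|_{L^1(\RR)}\lesssim\lambda^{1/4},\qquad|L(t)|\ge m_*/2\quad\text{for }t\ge3\lambda.
\end{equation}
Its transport operator is $D=\pa_t+v\pa_\theta+\Im(Le^{-i\theta})\pa_v$.

\subsection{Adapted coordinates}
The following lemma comes from classical averaging. Its proof is given in the Appendix.

\begin{lemma}\label{coord}
Let $L$ be a background. There is a smooth time dependent change of variables $(\psi,w)\mapsto(\theta,v)$, defined for $\psi\in\TT$ and $|w|\ge\lambda^2/4$, with $d\theta dv=\mathsf j(w)d\psi dw$, which has the following properties.

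\noindent(i) Each of the functions $u=\theta-\psi$, $v/w-1$, $\mathsf j-1$ satisfies $|\pa_\psi^l\pa_w^{l'}u|\lesssim|w|^{-2-l'}$.

\noindent(ii) $|Dw|+|D\psi-w|\lesssim(\lambda/|w|)^k$.

\noindent(iii) For $|w|\ge V/2$, write
\begin{equation}\label{fourier}
e^{i\theta}\pa_vw=\sum_n\mathsf a_ne^{in\psi},\qquad e^{i\theta}\pa_v\psi=\sum_n\mathsf b_ne^{in\psi},\qquad e^{i\theta}\mathsf j=\sum_n\mathsf c_ne^{in\psi}.
\end{equation}
The terms with $|n|>n_0=2k(k+2)$ contribute $O(\delta)$. The coefficients are slow of size $1$, and
\begin{equation}\label{leading}
\mathsf a_n=\mathbf 1_{n=1}+\mathbf 1_{n=2}\,\frac{\overline L}{w^2}+O(\Lambda V^{-3}),\qquad\mathsf c_n=\mathbf 1_{n=1}+O(V^{-2}),
\end{equation}
where the remainders are slow of the indicated sizes. These slow bounds are uniform in $w$ and also hold for all $w$-derivatives.

\noindent(iv) In the even case the change of variables is odd, and for $|w|\ge V/2$,
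$$\int_\RR|\pa_t\mathsf c_0|\,dt\lesssim1,\qquad\mathsf c_0(t,w)+\mathsf c_0(t,-w)=\sum_{j=1}^k\gamma_j(w)\,\mathsf p_j[L](t).$$
Here $\gamma_j(w)=O(|w|^{-j-1})$ depends only on $w$ and $M_\infty$. Each $\mathsf p_j$ is a universal real polynomial in $L,L',\dots$, whose monomials contain an even number, at most $j-1$, of derivatives.
\end{lemma}

\section{Construction of an approximate cascade}\label{sec3}

In this section a background $L$ is fixed. We look for a small oscillating field $P$ whose effect on the particles is to reproduce $P$ and to create a burst at time $T$, up to slow terms. The beams are
\begin{equation}\label{g0}
g_0=a\chi(w)\big(1+\cos(\psi-tw)\big),\qquad\chi(w)=\sum_{0<|j|\le V}\zeta\Big(\frac{w-jV}{\lambda^4}\Big).
\end{equation}
The support $\Omega$ of $\chi$ has measure at most $V^2$ and lies in $\{V/2\le|w|\le2V^2\}$.

\subsection{Pulses and waves}
A \emph{date} is an element of $T\QQ\cap(0,T]$. A \emph{pulse} of size $b$, carrier $j\in\ZZ$ and date $s$ is a function $e^{ijVt}u(t)$ with
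$$|t-s|^r|u^{(l)}(t)|\lesssim b\,\Gamma_l\qquad\text{for all }l,r\ge0.$$
A \emph{train} is a finite sum of pulses with nonzero carriers. A \emph{drift} of size $b$ is a slow function $u$ of size $b$ which, in the even case, also satisfies $\|u'\|_{L^1}\lesssim\lambda b$. A pulse with carrier $0$ is a drift. Throughout, the number of terms in finite sums, their integer labels and the rational numbers multiplying $T$ are independent of $\lambda$ and of the background.

Consider next a function
\begin{equation}\label{wave}
g=A(t,w)\,e^{i(n\psi+jVt+(\xi-qt)w)},\qquad n,j,q\in\ZZ,\quad\xi\in T\QQ,
\end{equation}
where $A$ vanishes for $w\notin\Omega$, and where the bounds
\begin{equation}\label{wavebound}
|w-j_0V|^r\,|t-s|^{r'}\,|\pa_t^l\pa_w^{l'}A|\lesssim b\,\Gamma_{l+r},\qquad l,l'\ge0,
\end{equation}
hold with $r=r'=0$. We say that $g$ is
\begin{itemize}
\item[--] \emph{tuned} if all $r\ge0$ are allowed, for some integer $j_0\ne0$;
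\item[--] \emph{forced} if all $r'\ge0$ are allowed, for some date $s$ (jointly with $r$ if $g$ is tuned);
\item[--] \emph{free} if $j=0$ and $q=n$.
\end{itemize}
We call $g$ a \emph{wave} of size $b$ if it is free or forced, and if it is tuned whenever $\xi\ne0$. For instance, $g_0$ is a sum of three free waves of size $a$.

\begin{lemma}\label{emit}
The magnetization $M_g$ of a wave of size $b\le1$ is negligible, except in the following two cases.

\noindent(i) $q=\xi=0$. Then $M_g$ has size $bV^2$. It is slow if $g$ is free, and is a pulse if $g$ is forced.

\noindent(ii) $q\ne0$ and $\xi/q$ is a date, equal to $s$ if $g$ is forced. Then $M_g$ is a pulse of size $b\Lambda^2$, carrier $j-qj_0$ and date $\xi/q$.
\end{lemma}

\begin{proof}
We have
$$M_g(t)=2\pi e^{ijVt}\int\mathsf c_{-n}A\,e^{i(\xi-qt)w}dw,$$
which gives (i). Integrating by parts in $w$, we get $|M_g|\lesssim V^2\langle\xi-qt\rangle^{-r}$ for all $r$, with an extra factor $\langle t-s\rangle^{-r}$ if $g$ is forced. Outside cases (i) and (ii), at each $t\in J$ one of these brackets is $\gtrsim\lambda$.

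In case (ii) the wave is tuned. Set $w=j_0V+w'$ and factor out $e^{i(j-qj_0)Vt}$. Time derivatives produce powers of $w'$, and powers of $t-\xi/q$ are converted into $w'$-derivatives. Two more powers of $w'$ make the integral converge. Thus \eqref{wavebound} bounds the $l$-th derivative, with any polynomial weight, by $b\,\Gamma_{l+2}\le b\Lambda^2\Gamma_l$.
\end{proof}

In particular, up to a negligible function, $M_{g_0}$ is equal to
\begin{equation}\label{Pi}
\Pi(t)=2\pi a\int\mathsf c_0(t,w)\chi(w)\,dw,
\end{equation}
which is slow of size $aV^2$.

For a rapidly decaying field $P(t)$, let $\cW[P]g$ be the solution, vanishing at $t=-\infty$, of
\begin{equation}\label{duh}
(\pa_t+w\pa_\psi)\,\cW[P]g=-\Im(Pe^{-i\theta})\,\big(\pa_vw\,\pa_wg+\pa_v\psi\,\pa_\psi g\big),
\end{equation}
where the series \eqref{fourier} on the right are truncated to $|n|\le n_0$.

\begin{lemma}\label{duhamel}
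Let $P$ be a pulse of size $b'$ and date $s$, and let $g$ be a wave \eqref{wave} of size $b$. Then $\cW[P]g$ is a finite sum of waves of size $bb'\langle\xi-qs\rangle$, of two kinds: waves forced at the date $s$, with the same $(q,\xi)$ as $g$, and free waves
\begin{equation}\label{newfree}
H(t-s)A(w)\,e^{i(n\psi+(\xi'-nt)w)},\qquad\xi'=\xi+(n-q)s.
\end{equation}
\end{lemma}

\begin{proof}
Since $|\xi-qt|\lesssim\langle\xi-qs\rangle\langle t-s\rangle$, the right side of \eqref{duh} is a sum of terms $F(t,w)e^{i(n\psi+jVt+(\xi-qt)w)}$, with new integers $n,j$. They are forced at the date $s$, have the announced size, and are tuned if $g$ is. Normalize this size to $1$ and set $\sigma=jV+(n-q)w$. The corresponding solution is
$$e^{i(n\psi+(\xi-nt)w)}\int_{-\infty}^te^{i\sigma t'}F(t',w)\,dt'.$$
Define
$$\widehat F(w)=\int_\RR e^{i\sigma(t'-s)}F(t',w)\,dt',\qquad\widetilde F=F-\widehat F\,e^{-i\sigma(t-s)}H'(t-s).$$
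Integration by parts in time gives
\begin{equation}\label{Fhat}
|\sigma|^r|\pa_w^{l'}\widehat F|\lesssim\Gamma_r.
\end{equation}
If $F$ is tuned, the same holds with an extra weight $|w-j_0V|^{r_1}$ on the left and $\Gamma_{r+r_1}$ on the right. Hence $\widetilde F$ satisfies the same bounds as $F$. Since $\int e^{i\sigma t}\widetilde F\,dt=0$, we have
$$\int_{-\infty}^te^{i\sigma t'}F\,dt'=e^{i\sigma s}\widehat F\,H(t-s)+e^{i\sigma t}G,$$
where
$$G=\int_0^{+\infty}e^{-i\sigma t'}\widetilde F(t-t',w)\,dt'=-\int_{-\infty}^0e^{-i\sigma t'}\widetilde F(t-t',w)\,dt'.$$
Using the first expression for $t\le s$ and the second for $t\ge s$, we see that $G$ also satisfies the bounds of $F$. It gives the forced wave.

The other term has the form \eqref{newfree}. If $n=q$, then $\xi'=\xi$, and it is tuned if $g$ is. If $n\ne q$, it is always tuned. Indeed, when $j/(q-n)$ is a nonzero integer $j_0$, this follows from \eqref{Fhat} and $\sigma=(n-q)(w-j_0V)$. Otherwise $|\sigma|\ge V/2$ on $\Omega$, so $\widehat F$ and its derivatives are smaller than any power of $1/\lambda$, and $j_0=1$ will do.
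\end{proof}

\begin{corollary}\label{multi}
Let $P_1,\dots,P_m$, $m\geq1$, be pulses of sizes $b_1,\dots,b_m\le1/T$, and let $b=aV^2\prod_l(Tb_l)$. The magnetization of $\cW[P_m]\cdots\cW[P_1]g_0$ is the sum of a train of size $b$, a drift of size $b/T$ and a negligible function.
\end{corollary}

\begin{proof}
Each application of Lemma \ref{duhamel} multiplies sizes by at most $Tb_l$. We apply Lemma \ref{emit} to the waves created by the last one. If $\xi=qs$, the last factor $T$ is absent, and each wave emits a pulse or a drift; for \eqref{newfree} with $n=0$ we use Lemma \ref{coord} (iv). If $\xi\ne qs$, the forced waves are negligible emitters, and so is \eqref{newfree} for $n=0$, because $\xi'\ne0$. For $n\ne0$, any pulse emitted has carrier $-nj_0\ne0$.
\end{proof}

\subsection{The leading echo}
We now compute the main part of the linear term. This is where $L\neq0$ matters.

\begin{lemma}\label{echo}
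Let $P$ be a pulse of size $b\le1/T$, carrier $2j\ne0$ and date $s\le T/2$. In Corollary \ref{multi}, the train emitted by $\cW[P]g_0$ can be taken equal to
\begin{equation}\label{echoformula}
\frac{\pi^2a\,t}{4j^2V^2}\,L(t/2)\,P(t/2)
\end{equation}
plus a train of size $abT\Lambda^3V^{-3}$.
\end{lemma}

\begin{proof}
We have $\pa_vg_0=a\chi\,t\sin(\psi-tw)\,\pa_vw$ up to terms of size $a$. The latter emit trains of size $abV^2\le abTV^{-3}$. The main term gives in \eqref{duh} the source
$$\frac{a\chi t}4\sum_{|n|\le n_0}\sum_{q=\pm1}q\,P\,\overline{\mathsf a_n}\,e^{i(q-n)\psi-iqtw}\ +\ \text{complex conjugate}.$$
Its forced waves have $\xi=0\ne qs$, so their emission is negligible. Its free waves are
\begin{equation}\label{freelin}
H(t-s)\,\frac{qa\chi}4\,e^{i(q-n)(\psi-tw)}\int_\RR t'P(t')\,\overline{\mathsf a_n}(t',w)\,e^{-int'w}dt'
\end{equation}
and their conjugates. The emission of \eqref{freelin} is negligible if $n=q$, and otherwise is concentrated at time $ns/(n-q)$. Because of the factor $H(t-s)$, it is negligible unless $n/q\ge2$. Among these terms, all but $(n,q)=(2,1)$ have size $abT\Lambda V^{-3}$, by \eqref{leading}.

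The term $(n,q)=(2,1)$ has size $abTV^{-2}$ and is tuned with $j_0=j$. It emits through $\mathsf c_1=1+O(V^{-2})$, and its conjugate through $\mathsf c_{-1}=O(V^{-2})$. We replace $\overline{\mathsf a_2}$ by $L/w^2$, and then $w^{-2}$ by $(jV)^{-2}$. Each replacement changes the wave by one of size $abT\Lambda V^{-3}$. By Lemma \ref{emit} (ii), all the errors so far emit trains of the announced size.

Removing $\chi$ and $H(t-s)$ has a negligible effect, since the integral in \eqref{freelin} is concentrated on $|w-jV|\lesssim\Lambda\ll\lambda^4$, and the emission near $t=2s$. What remains is
$$\frac{\pi a}{2j^2V^2}\iint t'L(t')P(t')\,e^{i(t-2t')w}dt'dw,$$
which equals \eqref{echoformula} by Fourier inversion.
\end{proof}

For a pulse $R$ of size $b$, carrier $j\ne0$ and date $s$, set
\begin{equation}\label{inverse}
\mathcal IR(t)=\frac{2j^2V^2}{\pi^2a}\,\frac{H(t-s/4)}{t\,L(t)}\,R(2t).
\end{equation}
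By \eqref{back}, this is a pulse of size $bV^2/(aT)$, carrier $2j$ and date $s/2$. For $P=\mathcal IR$, the function \eqref{echoformula} equals $R$ up to a negligible term, and the error in Lemma \ref{echo} has size $b\Lambda^3/V=b/\lambda$. We extend $\mathcal I$ to trains term by term.

\subsection{The response of the bulk}
In a field $\mathcal M(t)$, the moments $\mu_{l,n}=\iint(\lambda^{-1/2}v)^le^{in\theta}f\,d\theta dv$ of a transported density satisfy $\mu'=\mathcal A[\mathcal M]\mu$, where
$$(\mathcal A[\mathcal M]\mu)_{l,n}=in\lambda^{1/2}\mu_{l+1,n}+\frac l{2i\lambda^{1/2}}\big(\mathcal M\mu_{l-1,n-1}-\overline{\mathcal M}\mu_{l-1,n+1}\big).$$
Let $\mu^\flat$ be the convolution of $\mu$ with $\lambda H'(\lambda t)$, and let $Q$ be the convolution with $\mathbf 1_{t>0}-H(\lambda t)$. Both kernels are supported in $[0,1/\lambda]$, the second has $L^1$ norm at most $1/\lambda$, and
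\begin{equation}\label{split}
\mu=\mu^\flat+Q\mu'.
\end{equation}
Iterating this identity leads us to define, for any family $\mu$ of bounded functions,
\begin{equation}\label{defC}
\cC[\mu,\mathcal M]=\sum_{m=0}^{4k-1}\big((Q\mathcal A[\mathcal M])^m\mu^\flat\big)_{0,1}.
\end{equation}
Only the indices $l,|n|\le4k$ are involved. Suppose that $|\mu_{l,n}|\lesssim1$. Then $\mu^\flat$ is slow of size $1$, and $\cC[\mu,L]-\mu^\flat_{0,1}$ is slow of size $\lambda^{-1/2}$. Moreover, $\cC[\mu,L+P]-\cC[\mu,L]$ is a finite sum of terms that are multilinear in $(P,\overline P)$. Since $Q$ preserves pulses, each of them maps pulses of sizes $b_1,\dots,b_m$ to a pulse of size $\prod b_l$.

\subsection{The iteration}
Let $\tau\in(0,1)$ be a small constant, depending only on $\mathcal F$, to be fixed in Section \ref{sec4}. The burst that we want to produce is the train
$$B(t)=\rho\,H'\Big(\frac{t-T}\tau\Big)\cos Vt,\qquad\rho=aV^{-7}.$$
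In the even case we always assume that $\overline{\mu_{l,n}}=(-1)^l\mu_{l,n}$. The moments of even densities have this symmetry, and $\mathcal A[\mathcal M]$ preserves it for real $\mathcal M$.

\begin{proposition}\label{approx}
Let $L$ be a background and let $|\mu_{l,n}|\lesssim1$. There exist a train $P$ of size $V^{-5}T^{-1}$, a slow function $\ell_1$ of size $\lambda^{-1/2}$ and a real finite sum of waves $g$ such that, on $J$,
\begin{gather}
\big|Dg+\Im(Pe^{-i\theta})\pa_vg\big|\lesssim aT\delta,\qquad|\nabla_{\theta,v}g|\lesssim aT,\qquad|g(\lambda)-g_0(\lambda)|\lesssim\delta,\label{app1}\\
M_g+\cC[\mu,L+P]=\mu^\flat_{0,1}+\ell_1+P+B+O(\delta).\label{app2}
\end{gather}
In the even case, $P$ and $\ell_1$ are real, and for some real function $u$,
\begin{equation}\label{app3}
M_g=\Pi+B+u+O(\delta),\qquad\|u\|_{L^\infty}+\|u'\|_{L^1}\lesssim V^{-4}T^{-1}.
\end{equation}
\end{proposition}

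\begin{proof}
For a train $P$ of size $V^{-5}T^{-1}$, set $g[P]=\sum_{m=0}^k\cW[P]^mg_0$. The term of index $m$ has size $aV^{-5m}$. The errors in the transport equation come from the end of the series, from the truncation of \eqref{fourier} and from Lemma \ref{coord} (ii), and each is $O(aT\delta)$. At time $\lambda$, the waves given by Lemma \ref{duhamel} vanish or are smaller than any power of $1/\lambda$. Hence $g[P]$ satisfies \eqref{app1}.

Let $\mathcal N(P)=M_{g[P]}+\cC[\mu,L+P]-P$. We construct by induction trains $P_m$ of size $V^{-5}T^{-1}$ and $R_m$ of size $\rho\lambda^{-m}$, and drifts $u_m$ of size $V^{-5}T^{-1}$, such that
\begin{equation}\label{induc}
\mathcal N(P_m)=\Pi+\cC[\mu,L]+B-R_m+u_m+\text{negligible}.
\end{equation}
We start from $P_0=u_0=0$ and $R_0=B$, and set $P_{m+1}=P_m+\mathcal IR_m$. With $b=\rho\lambda^{-m}$, the increment has size $bV^2/(aT)\le V^{-5}T^{-1}$. Expand $\mathcal N(P_{m+1})-\mathcal N(P_m)$ by multilinearity, so that every term contains $\mathcal IR_m$ at least once. Apart from drifts of size $V^{-5}T^{-1}$ and negligible functions, we obtain:
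\begin{itemize}
\item[--] from $\cW[\mathcal IR_m]g_0$, the train $R_m$ plus a train of size $b/\lambda$, by Lemma \ref{echo};
\item[--] from the other terms of $g$, trains of size $aV^2\cdot V^{-5}\cdot bV^2/a=b/V$, by Corollary \ref{multi};
\item[--] from $\cC$ and from $-P$, trains of size $bV^2/(aT)\le b/V^2$.
\end{itemize}
This proves \eqref{induc} at rank $m+1$. In the even case the functions being decomposed are real, so we may replace each decomposition by its real part. As $\mathcal I$ commutes with conjugation, $P_m$ stays real.

We take $P=P_{2k}$, $g=g[P]$ and $\ell_1=\Pi+\cC[\mu,L]-\mu^\flat_{0,1}+u_{2k}$, which gives \eqref{app2}. Finally, \eqref{app3} holds with $u=P+\cC[\mu,L]-\cC[\mu,L+P]+u_{2k}$, because a pulse of size $b$ has total variation $\lesssim Vb$.
\end{proof}

\section{Correction to an exact solution}\label{sec4}

The error in \eqref{app2} would itself be amplified by echoes. We therefore do not compare the approximate solution with a true one. We keep the field prescribed and cancel the error by changing the initial datum, which is a linear problem.

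\subsection{Transport in a prescribed field}
We keep the objects of Proposition \ref{approx}. A small part of the error, of very high frequency, will have to remain in the field, and we describe it by its primitive. Let $Y\in C([0,2T])$ satisfy $|Y|\le\delta$ and $Y(\lambda)=0$. Consider the flow, starting at time $\lambda$, of the Hamiltonian
$$\tfrac12\big(v+\Im(Ye^{-i\theta})\big)^2-\Re\big((L+P)e^{-i\theta}\big).$$
It preserves the measure and satisfies
\begin{equation}\label{flow}
\dot\theta=v+O(\delta),\qquad\dot v=\Im\big((L+P)e^{-i\theta}\big)+O(\delta\langle v\rangle).
\end{equation}
Where $Y$ is $C^1$, a direct computation gives
\begin{equation}\label{gauge}
\ddot\theta=\Im\big((L+P+Y')e^{-i\theta}\big),\qquad\dot\theta(\lambda)=v(\lambda).
\end{equation}
For a density $f$ given at time $\lambda$, we write $\cE[f](t)=\iint e^{i\theta(t)}f$ for its magnetization at time $t$.

Consider a characteristic with $\lambda^2/2\le|w(\lambda)|\le T^7$. By Lemma \ref{coord} and \eqref{flow}, and since $\|P\|_{L^1}\lesssim V^{-5}T^{-1}$, we have on $J$
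\begin{equation}\label{fast}
|\dot w|+|\dot\psi-w|\lesssim|P|+T^{-4},\qquad|w(t)-w(\lambda)|\lesssim V^{-5}T^{-1}.
\end{equation}
To keep the datum nonnegative we shall add to it the function $h_0(v)=\lambda T^3\delta\,\zeta\big(v/(4T^6)\big)$. Let $C_*=1+\sup_{\mathcal F}\|f\|_{L^1}$.

\begin{lemma}\label{three}
Let $f\in\mathcal F$, and let $\mu^\sharp_{l,n}(t)=\iint(\lambda^{-1/2}v(t))^le^{in\theta(t)}f$. Then $|\mu^\sharp_{l,n}|\le C_*$ on $[0,2T]$ for $l\le4k$, and on $J$,
$$\big|\cE[f]-\cC[\mu^\sharp,L+P]\big|+\big|\cE[g_0(\lambda)]-M_g\big|+\big|\cE[h_0]\big|\lesssim T^2\delta.$$
\end{lemma}

\begin{proof}
Along \eqref{flow}, the quantity $e=1+\frac12(v-c)^2+|M_\infty|-\Re(L_\infty e^{-i\theta})$ satisfies
$$|\dot e|\lesssim(|L-L_\infty|+|P|)\sqrt e+\delta e.$$
By \eqref{back}, $|v(t)|\lesssim|v(\lambda)|+\lambda^{1/4}$, so the moments with $l\ge1$ are $O(\lambda^{-1/4})$. Next, \eqref{flow} gives $(\mu^\sharp)'=\mathcal A[L+P]\mu^\sharp+O(\delta)$. We insert this $4k$ times in \eqref{split}. Each factor $Q\mathcal A$ gains $\lambda^{-1/2}$, so $\mu^\sharp_{0,1}=\cC[\mu^\sharp,L+P]+O(\delta)$ on $J$.

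By \eqref{app1} and \eqref{flow}, the derivative of $g$ along characteristics is $O(aTV^2\delta)$. Hence $g(t)$ differs from the transport of $g_0(\lambda)$ by $O(aT^2V^2\delta)$. Both have supports of measure $O(V^2)$, and $aV^4\le1$.

Finally, $\iint e^{i\theta(t)}h_0(v(t))=0$, since the flow preserves the measure. Thus $|\cE[h_0]|\le\iint|h_0(v(t))-h_0(v(\lambda))|$. Only characteristics with $|v|$ of order $T^6$ contribute. For them $|v(t)-v(\lambda)|\lesssim V^{-5}T^{-1}$, by \eqref{fast} and Lemma \ref{coord} (i). We get $|\cE[h_0]|\lesssim\lambda V^{-5}T^2\delta$.
\end{proof}

\subsection{A moment problem}
The next lemma states that the frequencies between $\lambda^2$ and $T^6$ can be controlled from the initial datum at a polynomial cost. We write $\zeta_R$ for the Fourier multiplier in time with symbol $\zeta(\cdot/R)$, and extend functions on $J$ by zero.

\begin{lemma}\label{moment}
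For $r\in C(J)$, there exist $\phi\in L^2(J)$ and a smooth real function $h$ supported in $\{|v|\le4T^6\}$ such that
\begin{equation}\label{momenteq}
r+\cE[h]=\zeta_{\lambda^2/2}\,\phi+(1-\zeta_{T^6})\phi\quad\text{on }J,
\end{equation}
with $\|\phi\|_{L^2}\le2\|r\|_{L^2}$ and $|\pa^\beta h|\lesssim T^{|\beta|+1}\|r\|_{L^\infty}$. In the even case, if $r$ is real, then $\phi$ is real and $h$ is even.
\end{lemma}

\begin{proof}
Label the characteristics by $w=w(\lambda)$ and $y=\psi(\lambda)-\lambda w$, with $\lambda^2/2\le|w|\le2T^6$. Given a function $A(w)$ supported in this range, define $h$ by
$$h\,d\theta dv=\frac1\pi\Re\big(A(w)e^{-iy}\big)\,dydw.$$
We claim that
\begin{equation}\label{almostF}
\Big\|\cE[h]-\int A(w)e^{itw}dw\Big\|_{L^2(J)}\lesssim\lambda^{-1}\|A\|_{L^2}.
\end{equation}
By \eqref{fast}, $\psi(t)=y+tw+\sigma(t,y,w)$, where $\sigma$ vanishes at $t=\lambda$ and $\int_J\sup_{y,w}|\pa_t\sigma|\,dt\lesssim V^{-5}$. By Lemma \ref{coord} (i),
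$$e^{i\theta}=e^{i\psi}+\sum_n\mathsf d_n(t,w)e^{in\psi},\qquad|\mathsf d_n|+|w\,\pa_w\mathsf d_n|\lesssim\langle n\rangle^{-4}w^{-2}.$$
In $e^{i\theta(t)}$ we may replace $\mathsf d_n(t,w(t))$ by $\mathsf d_n(t,w)$. Indeed the error is $O(T^{-1}|w|^{-3})$, which has Hilbert--Schmidt norm $O(T^{-1/2})$ as a kernel in $(t,w)$. The term $n=0$ then disappears upon integration in $y$. The term $e^{i(y+tw)}$ gives the Fourier integral in \eqref{almostF}. It remains to bound from $L^2_w$ to $L^2_t$, uniformly in $y$, the kernels
$$e^{itw}(e^{i\sigma}-1)\qquad\text{and}\qquad e^{intw}\,\mathsf d_n(t,w)\,e^{in\sigma},\quad n\ne0.$$
The kernel $e^{intw}$ has norm at most $\sqrt{2\pi}$. Multiplying a kernel by a function $b(t,w)$ multiplies its norm by at most
$$\sup_w|b(\lambda,w)|+\int_J\sup_w|\pa_tb|\,dt,$$
as one sees by writing $b(t,w)=b(\lambda,w)+\int_J\mathbf 1_{t'<t}\,\pa_tb(t',w)\,dt'$. In the same way, the factor is at most $\int\sup_t|\pa_wb|\,dw$ if $b$ vanishes at $w=\pm\infty$. We use the first rule for the factors containing $\sigma$, and the second for $\mathsf d_n$. The resulting norms are $O(V^{-5})$ and $O(\langle n\rangle^{-3}\lambda^{-4})$, which proves \eqref{almostF}.

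For $\phi\in L^2(J)$, now choose
$$A(w)=-\frac1{2\pi}\Big(\zeta\Big(\frac w{T^6}\Big)-\zeta\Big(\frac{2w}{\lambda^2}\Big)\Big)\int_J\phi(t)e^{-itw}dt.$$
By \eqref{almostF}, $\cE[h]=-(\zeta_{T^6}-\zeta_{\lambda^2/2})\phi-\mathcal R\phi$, where $\mathcal R$ is a real-linear operator on $L^2(J)$ of norm at most $1/2$. Taking $\phi=(1+\mathcal R)^{-1}r$ gives \eqref{momenteq}. The bounds on $h$ follow from $|A^{(l)}|\lesssim T^{l+1/2}\|\phi\|_{L^2}$. In the even case the flow is odd. A real $\phi$ gives $A(-w)=\overline{A(w)}$, hence an even $h$, so $\mathcal R$ preserves real functions.
\end{proof}

\subsection{The fixed point}
We can now make the field self-consistent.

\begin{proposition}\label{exact}
Let $f\in\mathcal F$, let $\mathcal B=\{f'\in\cS_+:\|f'-f\|_N\le aV^{3N}\}$, and let $\Sigma:\mathcal B\to\cK$ be continuous for $\|\cdot\|_N$. The objects above can be chosen so that
$$\fin=f+g_0(\lambda)+h_0+h\in\mathcal B,\qquad(M_\infty,c)=\Sigma(\fin),\qquad\|h\|_{L^1}\lesssim T^9\delta,$$
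and so that the solution of \eqref{hmf} equal to $\fin$ at time $\lambda$ has the following property. Suppose that, for some $t_1\in J$,
\begin{equation}\label{quiet}
\int_\lambda^{t_1}|M-L_\infty|\,dt\le\lambda^{1/5},\qquad|M(t)-L_\infty(t)|\le\frac{m_*}8\quad\text{for }2\lambda\le t\le t_1.
\end{equation}

\noindent(i) On $[\lambda,\min(t_1,T)]$, the positions $\theta(t)$ along its characteristics are those of the flow \eqref{flow}, and $M=L+P+O(T^9\delta)$.

\noindent(ii) If $t_1=T+1$, then $\sup_{[T,T+1]}|M-U|\gtrsim\rho$, both for $U=L_\infty$ and for the constant $U=M(T)$.
\end{proposition}

\begin{proof}
We proceed in three steps.

\step{Step 1: The unknowns and the background.}
Let $\mathcal X$ be the set of $(M_\infty,c,\mu,\ell,Y)$ such that
\begin{itemize}
\item[--] $(M_\infty,c)\in\cK$;
\item[--] $\mu_{l,n}\in C([0,2T])$ and $|\mu_{l,n}|\le C_*$, for $l,|n|\le4k$;
\item[--] $\ell\in W^{k,\infty}(\RR)$ and $|\ell^{(l)}|\le\lambda^l$, for $0\le l\le k$;
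\item[--] $Y\in C([0,2T])$, $|Y|\le\delta$ and $Y(\lambda)=0$.
\end{itemize}
In the even case we also require that $\ell,Y$ be real and that $\mu$ have the symmetry stated above. The set $\mathcal X$ is convex, and closed for locally uniform convergence. Extending $\mu$ by zero, we define
$$L^\circ=\mu^\flat_{0,1}+\zeta_\Lambda\ell.$$
By Bernstein's inequality, $L^\circ$ is slow of size $1$. It need not satisfy \eqref{back}, so we cut it off. Set
$$\omega_1(t)=\lambda^{-1/4}\int_\lambda^{+\infty}H(t-t')\,|L^\circ-L_\infty|(t')\,dt',\qquad\omega_2(t)=\frac{16}{m_*^2}H(t-2\lambda)\,|L^\circ-L_\infty|^2(t),$$
$$L=L_\infty+H(t-\lambda+1)\,H(T+2-t)\,\zeta(\omega_1)\,\zeta(\omega_2)\,(L^\circ-L_\infty).$$
The derivatives of $\omega_1$ are bounded, so $L$ is slow of size $1$. If $\zeta(\omega_1(t))\ne0$, then $\int_\lambda^{t-1}|L^\circ-L_\infty|\le2\lambda^{1/4}$. For $t\ge3\lambda$, the factor $\zeta(\omega_2)$ ensures that $|L-L_\infty|\le m_*/2$. Hence $L$ is a background, with constants that are uniform on $\mathcal X$.

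\step{Step 2: The map.}
Proposition \ref{approx} provides $P,g,\ell_1$, and Lemma \ref{three} provides $\mu^\sharp$. On $J$, define
$$r=\cE[f+g_0(\lambda)+h_0]+\cC[\mu,L+P]-\cC[\mu^\sharp,L+P]-\mu^\flat_{0,1}-\zeta_\Lambda\ell_1-P-B.$$
We have $|(1-\zeta_\Lambda)\ell_1|\lesssim\Lambda^{-k}\lambda^k=\delta$. With \eqref{app2} and Lemma \ref{three}, this gives $|r|\lesssim T^2\delta$. We apply Lemma \ref{moment} to $r$, and set
$$\ell_2=\zeta_{\lambda^2/2}\,\phi,\qquad Z=(1-\zeta_{T^6})\phi,\qquad\ell^\sharp=\ell_1+\ell_2,\qquad Y^\sharp(t)=\int_\lambda^tZ.$$
Since $\|\phi\|_{L^2}\lesssim T^{5/2}\delta$, the Cauchy--Schwarz inequality on the Fourier side gives, for $l\le k$,
$$|\ell_2^{(l)}|\lesssim\lambda^{2l+1}T^{5/2}\delta=o(\lambda^l),\qquad|Y^\sharp|\lesssim T^{-3}\|\phi\|_{L^2}=o(\delta).$$
We also have $|\ell_1^{(l)}|=o(\lambda^l)$. Next, $|h|\lesssim T^3\delta$, so $h_0+h\ge0$ and $\|h\|_{L^1}\lesssim T^9\delta$. By \eqref{momenteq}, $Z$ is continuous and $O(T^9\delta)$ on $J$. Finally,
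$$\|g_0(\lambda)\|_N\lesssim aV^{2N}\lambda^N,\qquad\|h_0+h\|_N\lesssim T^{7N+4}\delta,$$
so that $\fin\in\mathcal B$. We have thus defined a map of $\mathcal X$ into itself,
$$(M_\infty,c,\mu,\ell,Y)\longmapsto\big(\Sigma(\fin),\mu^\sharp,\ell^\sharp,Y^\sharp\big).$$

For fixed $\lambda$, this map is continuous. Indeed, $L$ and the coordinates depend continuously on the unknowns in $C^\infty_{\rm loc}$. The functions $P$ and $\ell_1$ are obtained from them by a fixed finite list of products, derivatives and integrals with uniformly dominated integrands. The flow then depends continuously on the unknowns, uniformly on compact sets. Hence $r$ and the operator $\mathcal R$ are continuous in norm, and so are $\phi$ and $h$. The image of the map is relatively compact by Ascoli's theorem: $\mu^\sharp$ and $\ell^\sharp$ are uniformly Lipschitz, and $Y^\sharp$ is bounded in $H^1$. The Schauder--Tychonoff theorem gives a fixed point. At this point $\mu=\mu^\sharp$ and $Y'=Z$. Since $\zeta_\Lambda\ell_2=\ell_2$, equation \eqref{momenteq} becomes
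\begin{equation}\label{fixed}
\cE[\fin]=L^\circ+P+Z+B\quad\text{on }J.
\end{equation}

\step{Step 3: Comparison with the true solution.}
Let $t_2=\min(t_1,T+\tau)$. Let $t_*$ be the largest time in $[\lambda,t_2]$ such that $\omega_1\le1$ and $\omega_2\le1$ on $[\lambda,t_*]$. On this interval $L=L^\circ$. Set $d=M-(L+P+Z)$. By \eqref{fixed}, $d-B=M-\cE[\fin]$. By \eqref{gauge}, the difference $\vartheta$ between the true and the prescribed position of a particle satisfies $|\ddot\vartheta|\le|M||\vartheta|+|d|$, with zero Cauchy data. Therefore, on $[\lambda,t_*]$,
$$|d-B|(t)\le C\int_\lambda^t\sinh\big(C(t-t')\big)\,|d(t')|\,dt',$$
where $C$ depends only on $C_*$. Since $B=0$ for $t\le T$, we get $d=0$ there. For $t\geq T$ and $\tau$ small, we then get $|d-B|\le C'\tau^2\rho$, with $C'$ independent of $\tau$.

It follows that $M-L^\circ=d+P+Z$ is $o(1)$ in $L^1\cap L^\infty(\lambda,t_*)$. By \eqref{quiet}, $\omega_1(t_*)<1$ and $\omega_2(t_*)<1$. Hence $t_*=t_2$, which proves (i).

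If $t_1=T+1$, we have
$$\Big|\int d\,B\,dt\Big|\ge\int B^2dt-C''\tau^3\rho^2,\qquad\int B^2dt=\big(\tfrac12+o(1)\big)\tau\rho^2\int(H')^2.$$
We fix $\tau$ so small that the first quantity is $\gtrsim\rho^2$. The integral of the slow function $L-U$ against $B$ is smaller than any power of $1/\lambda$, by integration by parts. Moreover, $|P|+|Z|\lesssim\rho V^{-2}$ on $J$ by \eqref{aT}. Thus $|\int(M-U)B\,dt|\gtrsim\rho^2$, which gives (ii).
\end{proof}

\section{Proof of Proposition \ref{noball} and Theorem \ref{thm2}}\label{sec5}

It remains to verify \eqref{quiet}. For Proposition \ref{noball} it follows from the damping assumed for contradiction. For Theorem \ref{thm2} it follows from the stability inequality (S1).

\subsection{Proof of Proposition \ref{noball}}
Choose an integer $p\ge(3N+12)/\gamma$ and set $\kappa=1/(60p)$. Suppose that $\cD(n,\gamma,\langle t\rangle^\kappa)$ contains a ball centered at $f$. Let $\Sigma$ be the continuous map which associates with a datum its pair $(M_\infty,c)$. After shrinking the ball, we may assume that $\Sigma$ takes its values in a compact convex set $\cK\subset(\CC\setminus\{0\})\times\RR$. For even data $M$ is real, so we can take $\cK\subset\RR\times\{0\}$.

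We apply Proposition \ref{exact} with $\mathcal F=\{f\}$, $a=V^{-3N-4}$ and $T=V^p$. For $\lambda$ large, $\mathcal B$ is contained in the ball. The solution that we obtain therefore satisfies
$$|M-L_\infty|\le n\langle t-\lambda\rangle^{-\gamma},\qquad\int_J|M-L_\infty|\,dt\le nT^\kappa=n\lambda^{1/6}.$$
So \eqref{quiet} holds with $t_1=T+1$, and (ii) yields
$$V^{-3N-11}=\rho\lesssim nT^{-\gamma}\le nV^{-3N-12}.$$
This is false for large $\lambda$. The proof of Proposition \ref{noball}, and hence of Theorem \ref{thm1}, is complete. \qed

\subsection{Proof of Theorem \ref{thm2}}
We work in the even case, with $\cK=\{(m_0,0)\}$.

\step{Step 1: Choice of the datum.}
Let $\beta=\min(\alpha-1,\gamma)/(3N+12)$, and take
$$V=\eps^{-\beta},\qquad a=\eps V^{-3N-4},\qquad T=\lambda+\eps^{-\alpha}.$$
Then \eqref{aT} holds for a fixed integer $p$. By Lemma \ref{coord} (iv),
\begin{equation}\label{Pipoly}
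\Pi=\sum_{j=1}^k\pi_j\,\mathsf p_j[L],\qquad|\pi_j|\lesssim aV^{-j},
\end{equation}
where the numbers $\pi_j$ do not depend on $L$. Let $\Pi_0$ be the value of this expression for $L\equiv m_0$. To compensate for this static contribution of the beams, we apply Proposition \ref{exact} to $f=\nu_0f_0$, where $\nu_0=1-\Pi_0/m_0=1+O(a)$.

We obtain an even datum with $\|\fin-f_0\|_N\le\eps$. By (S2) and the continuity of the real function $M$, we have $\sup_t|M-m_0|=o(1)$. So the second condition of \eqref{quiet} always holds, and the first holds for $t_1=\lambda+1$.

\step{Step 2: An energy estimate.}
Assume \eqref{quiet} for some $t_1\in[\lambda+1,T]$. Let $\mathsf f(t)$ be the transport of $f_0$ by the characteristics of the solution. Set
$$x=\nu_0(M_{\mathsf f}-m_0),\qquad y=L-m_0,\qquad z=\Pi-\Pi_0,\qquad\eta=V^{-4}T^{-1}.$$
By Proposition \ref{exact} (i), Lemma \ref{three} and \eqref{app3}, we have on $[\lambda,t_1]$
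\begin{equation}\label{twoways}
M-m_0=x+z+u+O(T^9\delta)=y+P+O(T^9\delta).
\end{equation}
The functions $u$ and $P$ have supremum and total variation $O(\eta)$. Let
$$\Theta=\Theta(t_1)=\eta+\sup_{[\lambda,t_1]}|y|,$$
which is $o(1)$. Since $|y^{(k)}|\lesssim\Lambda^k\delta$, interpolation on intervals of length $1/\Lambda$ gives $|y^{(l)}|\lesssim\Lambda^l\Theta$ on $[\lambda,t_1]$, for $l\le k$. We split \eqref{Pipoly} into its linear and nonlinear parts in $y$. This gives $z=z_1+z_2$, with
\begin{equation}\label{zbounds}
|z|\lesssim a\Theta,\qquad z_1=\sum_{2l<k}\pi_l'\,y^{(2l)},\qquad|\pi_l'|\lesssim aV^{-2l},\qquad|z_2'|\lesssim a\Theta^2.
\end{equation}
In particular $|x-y|\lesssim a\Theta+\eta$.

Let $E=\nu_0\iint e_0(\mathsf f-f_0)\,d\theta dv$. Then $E(\lambda)=x(\lambda)=0$ and $E'=(M-m_0)x'$. Here $x'$ is bounded, because $0\le\nu_0\mathsf f\le f(t)$ and the kinetic energy is bounded. The function $\mathsf f$ is equimeasurable with $f_0$, and $x=o(1)$. Since
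$$\mathcal H(\mathsf f)-\mathcal H(f_0)=\iint e_0(\mathsf f-f_0)\,d\theta dv-\tfrac12(M_{\mathsf f}-m_0)^2$$
and $|M_{\mathsf f}-m_0|\le\|\mathsf f-f_0\|_{L^1}$, inequality (S1) gives $E-\frac12x^2\gtrsim x^2$. With \eqref{twoways}, we get for $t\le t_1$
$$x(t)^2\lesssim\Big|\int_\lambda^t(z+u)\,x'\,dt'\Big|+T^{10}\delta.$$
We integrate by parts. The term containing $u$ is $O(\eta\Theta)$. By \eqref{twoways}, the other one is
$$O(a\Theta^2)-\int_\lambda^tz'\,(y-z+P-u)\,dt'+O(T^{10}\delta).$$
The products $z'z$ and $z_1'y$ are total derivatives, the second because $z_1$ contains only derivatives of even order. They contribute $O(a\Theta^2)$. One more integration by parts bounds the contribution of $z'(P-u)$ by $O(a\Theta\eta)$. Finally, $|z_2'y|\lesssim a\Theta^3$. As $T^{10}\delta\le\eta^2$, we find $\Theta^2\lesssim\eta\Theta+a\Theta^2+a(t_1-\lambda)\Theta^3$, that is,
\begin{equation}\label{boot}
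\Theta\le C\eta+Ca(t_1-\lambda)\Theta^2.
\end{equation}

\step{Step 3: Conclusion.}
For $t_1=\lambda+1$, \eqref{boot} gives $\Theta\le2C\eta$. Since $\Theta$ is continuous in $t_1$ and $aT\eta\to0$, this bound persists as long as \eqref{quiet} holds. It implies $|M-m_0|\lesssim\eta$, hence $\int_\lambda^{t_1}|M-m_0|\lesssim V^{-4}$. Therefore \eqref{quiet} holds up to $t_1=T$, and $|M-m_0|\le\eps^\alpha$ on $[\lambda,T]$.

Since $M-m_0=o(1)$, \eqref{quiet} also holds for $t_1=T+1$. Proposition \ref{exact} (ii) then gives
$$\sup_{[T,T+1]}|M-M(T)|\gtrsim\rho=\eps V^{-3N-11}\ge V\eps^{1+\gamma}.$$
Translating time by $\lambda$ completes the proof of Theorem \ref{thm2}. \qed

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{coord}]
Let $\Phi=-\Re(Le^{-i\theta})$ be the potential. We use the canonical transformation $(\theta,v)\mapsto(\varphi,I)$ given by
$$v=I+\pa_\theta S,\qquad\varphi=\theta+\pa_IS,\qquad S=\sum_{j=1}^kS_j(t,\theta)I^{-j}.$$
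The trigonometric polynomials $S_j$ have zero mean and are defined by
$$\pa_\theta S_1=-\Phi,\qquad\pa_\theta S_{j+1}=K_j(t)-\pa_tS_j-\frac12\sum_{l+l'=j}\pa_\theta S_l\,\pa_\theta S_{l'},$$
where $K_j$ makes the mean of the right side vanish. In particular $K_1=0$. Give the weight $2$ to $L$ and $\overline L$, and the weight $1$ to $\pa_t$. By induction, $S_j$ has degree at most $j$ in $\theta$, and its coefficients are homogeneous differential polynomials in $(L,\overline L)$ of weight $j+1$. Likewise $K_j$ has weight $j+2$. So their monomials contain at most $j-1$ and $j$ derivatives respectively. Since $K_j$ is the mean of the quadratic terms, its monomials in fact contain at most $j-2$ derivatives.

Thus $|S_j|\lesssim\lambda^{j-1}$, and $|\pa_\theta^l\pa_I^{l'}S|\lesssim|I|^{-1-l'}$ for $|I|\ge\lambda^2/8$. The transformation is therefore well defined there. The new Hamiltonian is
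$$\frac{I^2}2+K+I^{-k}\pa_tS_k+\frac12\sum_{l+l'\ge k}I^{-l-l'}\pa_\theta S_l\,\pa_\theta S_{l'},\qquad K=\sum_{j=2}^{k-1}K_j(t)I^{-j}.$$
The last two terms and their gradients are $O((\lambda/|I|)^k)$.

Let $K_\infty$ be the function $K$ built from $L_\infty$. It does not depend on $t$, since the corresponding $S_j$ are functions of $\theta-ct$. We define
$$w=I+K_\infty'(I),\qquad\psi=\varphi-\Psi(t,I),\qquad\Psi=\int_\lambda^t\pa_I(K-K_\infty)\,dt'.$$
Then $\mathsf j=dI/dw$. By interpolation and \eqref{back}, for $l\le k$,
$$\|(L-L_\infty)^{(l)}\|_{L^1}\lesssim\lambda^{3l/2}\big(\lambda^{1/4}+\lambda^{-3k/2}\,T\lambda^k\big)\lesssim\lambda^{3l/2+1/4}.\eqno({\rm A.1})$$
Hence $|\pa_I^{l'}\Psi|\lesssim\lambda^{1/4}|I|^{-3-l'}$, and Items (i) and (ii) follow.

Let now $|w|\ge V/2$. The function $S_j$ is slow of size $\Lambda^{j-1}$, and $\Psi$ is slow of size $\Lambda V^{-3}$. Since $\Gamma_l\Gamma_{l'}\le\Gamma_{l+l'}$, slow bounds are preserved by composition and by inversion of $\theta\mapsto\psi$. Up to slow functions of size $\Lambda V^{-3}$, we have
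$$\theta=\psi+\frac{S_1(t,\psi)}{w^2},\qquad\pa_vw=1-\frac{\Phi(t,\psi)}{w^2},\qquad\mathsf j=1.$$
As $iS_1-\Phi=\overline Le^{i\psi}$, this gives \eqref{leading}. On the strip $|\Im\theta|\le k^{-1}\log V$, the function $\pa_IS$ and its first derivatives are $O(1/V)$. Hence $\psi\mapsto\theta$ extends holomorphically to $|\Im\psi|\le(2k)^{-1}\log V$, where the three functions in \eqref{fourier} are $O(V)$. Their Fourier coefficients are therefore $O(V^{1-|n|/(2k)})$, uniformly in $n$. This ends the proof of (iii).

In the even case, an induction shows that $S_j(t,-\theta)=(-1)^jS_j(t,\theta)$ and that $K_j=0$ for odd $j$. So the change of variables is odd. Changing variables from $\psi$ to $\theta$, we get
$$\mathsf c_0=-\frac{\mathsf j(w)}{2\pi}\sum_{j=1}^kj\,I^{-j-1}\int_\TT e^{i\theta}\pa_\theta S_j\,d\theta.$$
Since $L_\infty$ is constant, the bound on $\int|\pa_t\mathsf c_0|\,dt$ follows from (A.1). In $\mathsf c_0(t,w)+\mathsf c_0(t,-w)$ only the odd indices $j$ remain. For these the integral is real and the weight $j+1$ is even, so every monomial contains an even number of derivatives. This proves (iv).
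\end{proof}

\end{document}
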